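\documentclass[leqno,12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\BigC}{Big}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\NE}{\overline{\mathrm{NE}}}
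\newcommand{\can}{\mathrm{can}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Minimal models for automorphism groups]
{Minimal models for infinite groups of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary group of automorphisms of a smooth complex projective
variety. We show that a minimal model program can be run so that a finite-index
subgroup of $G$ acts biregularly at every step. It leads either to an equivariant
Mori fibre space or to a quasi-minimal model of the action, which is unique up to
isomorphism in codimension one. Actions of general type have a minimal model and a
unique canonical model.

Every cohomologically hyperbolic automorphism is of general type in this sense, even
on a rational variety. Hence birational conjugacies between such automorphisms are
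isomorphisms of their canonical models, and the whole birational normalizer of such
an automorphism acts biregularly on one projective variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety and $G\leq\Aut(X)$ a subgroup. One
would like to study $G$ on a birational model of $X$ which is as simple as possible
and on which the action is still biregular.

For compact complex manifolds in Fujiki's class, Jia and Meng
\cite[Theorem~1.1]{JM22} found an equivariant K\"ahler model when $G$ fixes a big
class. They deduced that such a group is virtually contained in $\Aut_0(X)$, which
extends a theorem of Fujiki \cite{Fuj78} and Lieberman \cite{Lie78}. On a projective
variety these groups act on the cone of curves through a finite group, so the minimal
model program (MMP) applies to them; see \cite{Pro21}. The groups of dynamical
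interest are the remaining ones. For them, a $K_X$-negative extremal ray may have an
infinite orbit, and contracting or flipping it destroys the regularity of the action.
Lesieutre \cite[\S1]{Les18} isolates this as the obstacle to continuing the MMP,
already for threefolds.

Beyond surfaces (cf.~\cite{Can14}), equivariant programs have been built under strong
assumptions on the dynamics. Zhang \cite{Zha16} constructed one, by contracting
periodic extremal rays, for abelian groups of positive entropy and maximal rank
$\dim X-1$. Zhong \cite{Zho22} treated such groups on K\"ahler threefolds, and Li
\cite{Li26} treated a fibred version assuming termination of flips. There is also the
program of Meng and Zhang for int-amplified endomorphisms (cf.~\cite{MZ23}), which
does not cover automorphisms.

In this paper we make no assumption on $G$. The idea is to ask for positivity of the
canonical divisor only on the curves whose degree stays bounded under $G$. Whenever
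this positivity fails, there is an extremal ray with finite orbit to work with. When
it holds, it is enough to make the model unique.

We call a class in $N_1(X)$ \emph{periodic} if its $G$-orbit is finite. A curve $C$
is \emph{bounded} if its class is periodic, or equivalently, if the curves $g(C)$,
$g\in G$, have bounded degree. The curve itself need not be periodic. We say that the
action of $G$ is
\begin{itemize}
\item \emph{uniruled} if a very general point of $X$ lies on a bounded rational
curve;
\item \emph{of general type} if $K_X\cdot c>0$ for every non-zero periodic class $c$
in the movable cone of curves.
\end{itemize}
A \emph{model} is a birational map $X\dashrightarrow Y$ to a normal projective
variety on which some finite-index subgroup of $G$ acts biregularly. A model $Y$ is
\begin{itemize}
\item \emph{$G$-canonical} if it has canonical singularities and $K_Y\cdot C>0$ for
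every bounded curve $C$;
\item \emph{$G$-minimal} if it is $\Q$-factorial terminal and $K_Y\cdot C\geq0$ for
every bounded curve $C$;
\item \emph{$G$-quasi-minimal} if it is $\Q$-factorial terminal and $K_Y$ is a limit
of classes $M+\theta$, where $M$ lies in the cone generated by movable divisors and
$\theta$ vanishes on all periodic classes.
\end{itemize}
For trivial $G$ these are the usual notions, the last one being modelled on that of
Prokhorov and Shramov \cite{PS14}. A $G$-minimal model is $G$-quasi-minimal by
Lemmas~\ref{lem-dual} and~\ref{lem-ray}.

Our main results are the following existence and uniqueness theorems.

\begin{theorem}\label{main-thm}
Let $X$ be a smooth projective variety and $G\leq\Aut(X)$ any subgroup. Then there is
a finite sequence of $K$-negative divisorial contractions and flips
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_k=Y
\]
such that a finite-index subgroup of $G$ acts biregularly on every $X_i$ and the
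following hold.
\begin{enumerate}
\item If the action is uniruled, then $Y$ is an equivariant Mori fibre space.
\item If the action is not uniruled, then $Y$ is $G$-quasi-minimal.
\item If the action is of general type, then $Y$ is $G$-minimal, and there is a
crepant birational morphism from $Y$ onto a $G$-canonical model $X_{\can}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main-thm-unique}
Let $Y$ and $Y'$ be two models, and $\psi\colon Y\dashrightarrow Y'$ the induced
birational map.
\begin{enumerate}
\item If $Y$ is $G$-quasi-minimal and $Y'$ is $\Q$-factorial terminal, then $\psi$
contracts no divisor. In particular, any two $G$-quasi-minimal models are isomorphic
in codimension one.
\item If $Y$ and $Y'$ are $G$-minimal, then $\psi$ is crepant.
\item If $Y$ and $Y'$ are $G$-canonical, then $\psi$ is an isomorphism.
\end{enumerate}
\end{theorem}

So in the non-uniruled case no further divisor can be removed, by any method, while
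keeping a $\Q$-factorial terminal variety and a biregular action.

\begin{remark}\label{rem-scope}
Theorem~\ref{thm-pairs} is the version of Theorem~\ref{main-thm} for klt pairs. In
case (2), $Y$ can be taken $G$-minimal whenever terminal flips terminate in dimension
$\dim X$, for example when $\dim X\leq4$ \cite[Theorem~5-1-15]{KMM87}. We do not
prove this in every dimension for actions which are neither uniruled nor of general
type. Termination with scaling, as in \cite{HW26}, does not apply directly, because
our scaled divisors are non-negative only on bounded curves. We also do not treat
non-projective K\"ahler manifolds. All the theorems and corollaries of this
introduction are unconditional.
\end{remark}

Uniruled actions reduce to the others through a dynamical form of the maximal
rationally connected fibration of Campana and Koll\'ar--Miyaoka--Mori
(cf.~\cite[IV.5]{Kol96}).

\begin{corollary}\label{main-cor-mrc}
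There are a smooth model $X'$ and a fibration $\pi\colon X'\to Z$ onto a smooth
projective variety, equivariant for a finite-index subgroup of $G$, such that
\begin{enumerate}
\item the general fibre is rationally connected, and every curve contracted by $\pi$
is bounded;
\item the action on $Z$ is not uniruled.
\end{enumerate}
This fibration is unique up to birational equivalence.
\end{corollary}

The dynamical degree $d_j(f)$ of an automorphism $f$ is its spectral radius on
$H^{j,j}(X)$. One calls $f$ \emph{cohomologically hyperbolic} if some $d_p(f)$ is
strictly larger than all the others. On a surface this just means positive entropy.
In that case Cantat \cite{Can11} controlled the birational centralizer of $f$ by
means of the action on an infinite-dimensional hyperbolic space. The canonical model
gives a replacement in every dimension.

\begin{corollary}\label{main-cor-hyp}
Let $f$ be a cohomologically hyperbolic automorphism of a smooth projective variety
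$X$. Then the action of any subgroup of $\Aut(X)$ containing $f$ is of general type.
In particular, there is a unique $\langle f\rangle$-canonical model $X_f$, and:
\begin{enumerate}
\item every birational conjugacy between two such automorphisms is an isomorphism of
their canonical models;
\item the normalizer of $\langle f\rangle$ in $\Bir(X)$ acts biregularly on $X_f$;
\item the centralizer of $f$ in $\Bir(X)$ acts on $N^1(X_f)$ with finite kernel.
\end{enumerate}
\end{corollary}

More generally, let $\Comm(G)$ be the group of all $h\in\Bir(X)$ such that
$G\cap hGh^{-1}$ has finite index in both $G$ and $hGh^{-1}$. It contains $G$ and the
normalizer of $G$. Recall that $G$ is \emph{primitive} if it preserves no rational
fibration $X\dashrightarrow Z$ with $0<\dim Z<\dim X$. The second assertion below
carries the bound on torsion subgroups in \cite[Corollary~1.5]{JM22} over to these
groups of birational maps.

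\begin{corollary}\label{main-cor-comm}
Let $X$ be a smooth projective variety and $G\leq\Aut(X)$.
\begin{enumerate}
\item Suppose that the action is of general type. Then $\Comm(G)$ acts biregularly on
$X_{\can}$, and the centralizer of $G$ in $\Bir(X)$ acts on $N^1(X_{\can})$ with
finite kernel.
\item Suppose that the action is not uniruled. This holds if $G$ is primitive and has
infinite image in $\GL(N^1(X))$. Then $\Comm(G)$ acts by pseudo-automorphisms on every
$G$-quasi-minimal model. Moreover, every torsion subgroup of $\Comm(G)$ has an abelian
subgroup of index at most a constant $J=J(X,G)$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}

Varieties are normal and projective over $\mathbb{C}$, and boundaries are effective
$\Q$-divisors. Actions are biregular unless stated otherwise, and need not be
faithful. We follow the terminology of \cite{KM98}. The spaces $N^1(X)$ and $N_1(X)$
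have real coefficients. We write $\Amp(X)$, $\BigC(X)$ and $\Mov(X)$ for the cones
generated by ample, big and movable divisors. A class in $N_1(X)$ is \emph{movable} if
it is non-negative on all effective Cartier divisors. Movable classes lie in $\NE(X)$.

Canonical resolution is a sequence of blowups along centres invariant under all
automorphisms \cite[Theorem~13.2]{BM97}. Applying it to a graph, we see that any two
models are dominated by a smooth one.

Let $G$ act on $X$. Denote by $G^0$ the preimage in $G$ of the identity component of
the Zariski closure of its image in $\GL(N^1(X))$. It has finite index in $G$ and
fixes every periodic class. So the periodic classes form a rational subspace of
$N_1(X)$. Its annihilator is
\[
I(X)\coloneqq\operatorname{span}\{g^*D-D\mid D\in N^1(X),\ g\in H\},
\]
where $H$ is any finite-index subgroup of $G^0$. Consequently, a linear map
$N^1(X)\to N^1(Y)$ commuting with a finite-index subgroup sends $I(X)$ into $I(Y)$.

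\begin{definition}
A class $D\in N^1(X)$ is \emph{$G$-nef} if it is non-negative on all periodic classes
in $\NE(X)$. It is \emph{$G$-pseudo-effective} (resp.~\emph{$G$-big}) if it is
non-negative (resp.~positive) on all non-zero periodic movable classes.
\end{definition}

These notions do not change when $G$ is replaced with a finite-index subgroup, so
they make sense on every model. A $G$-nef class is $G$-pseudo-effective.

\begin{lemma}\label{lem-dual}
The $G$-big classes form the cone $\BigC(X)+I(X)$, and the $G$-pseudo-effective
classes form its closure. The $G$-nef classes form the closure of $\Amp(X)+I(X)$.
\end{lemma}

\begin{proof}
The cones $\BigC(X)+I(X)$ and $\Amp(X)+I(X)$ are open and convex. Their duals consist
of the periodic movable classes and of the periodic classes in $\NE(X)$, respectively.
The closure of a non-empty open convex cone is its double dual, and the cone itself
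consists of the vectors which are positive on all non-zero elements of the dual.
\end{proof}

\begin{lemma}\label{lem-transfer}
Let $\varphi\colon X\dashrightarrow Y$ be an equivariant birational contraction of
$\Q$-factorial varieties. Suppose that $D\equiv\varphi^*\varphi_*D+E$ with $E\geq0$.
Then $D$ is $G$-big (resp.~$G$-pseudo-effective) if and only if $\varphi_*D$ is.
\end{lemma}

\begin{proof}
The linear maps $\varphi_*$ and $\varphi^*$ are equivariant and preserve bigness.
Adding $E$ preserves bigness as well. Now apply Lemma~\ref{lem-dual}.
\end{proof}

The assumption holds when $\varphi$ is a sequence of divisorial contractions and flips
of rays on which $D$ is non-positive.

Under an equivariant morphism, the image of a bounded curve is a point or a bounded
curve. We need several cases of the converse.

\begin{lemma}\label{lem-lift}
Let $\pi\colon X\to Z$ be a surjective equivariant morphism. Assume one of the
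following:
\begin{enumerate}
\item there is a $G$-invariant $\pi$-ample class $L\in N^1(X)$;
\item the kernel of $\pi_*\colon N_1(X)\to N_1(Z)$ consists of periodic classes;
\item $\pi$ is birational.
\end{enumerate}
Then a curve $C\subset X$ is bounded if and only if $\pi(C)$ is a point or a bounded
curve.
\end{lemma}

\begin{proof}
Suppose that $\pi_*[C]$ is periodic.

In case (1), choose an ample $A$ on $Z$ with $L+\pi^*A$ ample. The degree
\[
(L+\pi^*A)\cdot g(C)=L\cdot C+A\cdot g_*\pi_*[C]
\]
is bounded independently of $g$.

In case (2), take a finite-index subgroup $H$ fixing $\pi_*[C]$ and every element of
$\Ker\pi_*$. For $g\in H$, the class $v\coloneqq g_*[C]-[C]$ lies in $\Ker\pi_*$.
Hence $[C]+mv=g^m_*[C]\in\NE(X)$ for all $m\in\Z$. Since $\NE(X)$ contains no line,
$v=0$.

In case (3), let $W_0\to Z$ be the canonical resolution. Let $W$ be the canonical
resolution of the normalized graph of $X\dashrightarrow W_0$. The morphism $W_0\to Z$
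satisfies (1), being a composition of blowups of invariant centres. The morphism
$W\to W_0$ also satisfies (1). Indeed, it has a relatively ample exceptional divisor
\cite[Lemma~2.62]{KM98}, and we can sum this divisor over its finite orbit. So a curve
in $W$ mapping onto $C$ is bounded, and then $C$ is bounded.
\end{proof}

We use three results from the ordinary MMP. The first collects the cone and
contraction theorems \cite[Theorem~3.7]{KM98} and the existence of flips
\cite[Corollary~1.4.1]{BCHM10}.

\begin{theorem}\label{thm-cone}
Let $(X,B)$ be a $\Q$-factorial klt pair of dimension $n$.
\begin{enumerate}
\item Every $(K_X+B)$-negative extremal ray of $\NE(X)$ is spanned by a curve $C$ with
$-(K_X+B)\cdot C\leq2n$. If $B$ is big, there are only finitely many such rays.
\item Every $(K_X+B)$-negative face $F$ is spanned by finitely many such rays. There
is a unique contraction $\pi\colon X\to Z$ which contracts exactly the curves with
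class in $F$. A $\Q$-divisor vanishing on $F$ is $\Q$-linearly equivalent to the
pullback of a $\Q$-Cartier divisor on $Z$.
\item The flip of a small $(K_X+B)$-negative extremal contraction exists.
\end{enumerate}
\end{theorem}

The finiteness in (1) comes from the usual observation that a big klt boundary can be
written as $B\sim_\Q A'+B'$, with $A'$ ample and $(X,B')$ klt. It follows from (2)
that $\Ker\pi_*$ is the span of $F$. An automorphism preserving $F$ descends to $Z$ by
uniqueness. If $F$ is a flipping ray, the automorphism also acts on the flip, because
the flip does not depend on the choice of a divisor negative on $F$.

The second result is the finiteness of models \cite[Theorem~E]{BCHM10}.

\begin{theorem}\label{thm-finite}
Let $(X,B)$ be a $\Q$-factorial klt pair with $B$ big, and $X\to Z$ a morphism. Up to
isomorphism of the target, there are only finitely many birational maps
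$X\dashrightarrow X'$ which are weak log canonical models of $(X,B)$ over $Z$.
\end{theorem}

The third is due to Han, Qi and Zhuang \cite[Theorem~1.1]{HQZ25}.

\begin{theorem}\label{thm-hqz}
Let $(X,B)$ be a $\Q$-factorial klt pair with $B$ big. Then there is an integer $r$
such that, after any sequence of steps of a $(K_X+B)$-MMP, every Weil divisor has
Cartier index at most $r$.
\end{theorem}

\section{Equivariant minimal model program}

This section contains the proof of Theorem~\ref{main-thm}. Throughout, $G$ acts on a
$\Q$-factorial variety $X$ of dimension $n$. Boundaries are \emph{not} assumed to be
invariant.

We begin by finding extremal rays with finite orbit. The boundedness argument is akin
to the cone analysis in \cite[Proposition~2.9]{MZ18}, but our invariant vector may lie
on the boundary of the cone.

\begin{lemma}\label{lem-ray}
Let $c=c_1+\dots+c_m$ be a periodic class, with all $c_j\in\NE(X)$. Then each $c_j$
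has a bounded orbit. Consequently, for a klt pair $(X,B)$ the following are
equivalent:
\begin{enumerate}
\item $K_X+B$ is $G$-nef;
\item $K_X+B$ is non-negative on every bounded curve;
\item no $(K_X+B)$-negative extremal ray is spanned by a bounded curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be ample and $g\in G^0$. Then $\sum_jg_*c_j=c$, so
\[
0\leq A\cdot g_*c_j\leq A\cdot c.
\]
This proves the first assertion.

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. Suppose that
$(K_X+B)\cdot c<0$ for a periodic $c\in\NE(X)$. Write $c=\sum c_j$, where each $c_j$
spans an extremal ray. Some $c_j$ is $(K_X+B)$-negative, hence a positive multiple of
the class of a curve. This curve is bounded by the first assertion, so (3) fails.
\end{proof}

The next lemma takes the place of the base-point-free theorem.

\begin{lemma}\label{lem-bpf}
Let $(X,B)$ be klt with $B$ big, and suppose that $D\coloneqq K_X+B$ is $G$-nef. Then
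\[
F\coloneqq\{c\in\NE(X)\mid c\text{ is periodic and }D\cdot c=0\}
\]
is a face of $\NE(X)$, and it has a $G^0$-equivariant contraction $\pi\colon X\to Z$
as in Theorem~\ref{thm-cone}(2). Moreover $D\sim_\Q\pi^*D_Z$, where $D_Z$ is positive
on every bounded curve of $Z$.
\end{lemma}

\begin{proof}
Write $B\sim_\Q A'+B'$ with $A'$ ample and $(X,B')$ klt. Let $c\in F$, and let
$c=\sum c_j$ be any decomposition into generators of extremal rays. Each $c_j$ has a
bounded orbit by Lemma~\ref{lem-ray}. If $D\cdot c_j<0$, then $c_j$ is proportional to
a bounded curve, which is impossible as $D$ is $G$-nef. Hence $D\cdot c_j=0$ for all
$j$. Then
\[
(K_X+B')\cdot c_j=-A'\cdot c_j<0.
\]
So $c_j$ is proportional to a curve, this curve is bounded, and $c_j\in F$. Every
decomposition of $c$ in $\NE(X)$ can be refined to one of the above kind. Thus $F$ is
a face.

This face is $(K_X+B')$-negative and is fixed pointwise by $G^0$. So
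Theorem~\ref{thm-cone}(2) gives $\pi$ and $D_Z$. By Lemma~\ref{lem-lift}(2), a bounded
curve in $Z$ is the image of a bounded curve $C$ in $X$. Since $C$ is not contracted,
$[C]\notin F$, and so $D\cdot C>0$.
\end{proof}

We now run the program. It follows the MMP with scaling of \cite{BCHM10}, with
$G$-nefness in place of nefness. A divisor and its birational transforms are denoted
by the same letter.

\begin{proposition}\label{prop-scaling}
Let $(X,B)$ be klt. Let $A\geq0$ be an ample $\Q$-divisor such that $(X,B+A)$ is klt
and $K_X+B+A$ is ample. Put $D_t\coloneqq K_X+B+tA$. Then there are a
$G^0$-equivariant $(K_X+B)$-MMP
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots
\]
and rational numbers $1=\lambda_{-1}\geq\lambda_0\geq\lambda_1\geq\dots\geq0$ with the
following properties.
\begin{enumerate}
\item $D_t$ is $G$-nef on $X_i$ for $\lambda_i\leq t\leq\lambda_{i-1}$.
\item If $\lambda_i>0$, then the next step is given by an extremal ray $R_i$ spanned by
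a bounded curve, with $D_{\lambda_i}\cdot R_i=0$ and $A\cdot R_i>0$.
\item The program ends with a Mori fibre space, or ends with $\lambda_i=0$, or is
infinite with $\lambda_i\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the ray.}
Suppose that $X_i$ has been constructed and that $D_{\lambda_{i-1}}$ is $G$-nef on it.
For $0\leq t\leq\lambda_{i-1}$, all the previous steps are $D_t$-non-positive, so
$(X_i,B+tA)$ is klt. Also $A$ is big on $X_i$. The representation $N^1(X_i)$ of $G^0$
is a quotient of $N^1(X)$. So the image of $G^0$ in $\GL(N^1(X_i))$ has connected
Zariski closure, and $G^0$ fixes every periodic class on $X_i$.

Let $\lambda=\lambda_i$ be the least $t\geq0$ for which $D_t$ is $G$-nef on $X_i$.
Then (1) holds by convexity. If $\lambda=0$, we stop.

Otherwise fix a rational $s\in(0,\lambda)$. For each rational $t\in(s,\lambda)$,
Lemma~\ref{lem-ray} gives an extremal ray $R$, spanned by a bounded curve, with
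\[
D_t\cdot R<0\leq D_\lambda\cdot R.
\]
Then $A\cdot R>0$ and $D_s\cdot R<0$. There are only finitely many $D_s$-negative
extremal rays, as $B+sA$ is big. So a single ray $R_i$ works for a sequence of values
of $t$ tending to $\lambda$. It satisfies $D_\lambda\cdot R_i=0$ and
$D_0\cdot R_i<0$. In particular $\lambda$ is rational.

\emph{Step 2: the next model.}
The contraction $X_i\to Z_i$ of $R_i$ is $G^0$-equivariant. If it is of fibre type, we
stop. Otherwise, let $X_{i+1}$ be $Z_i$ in the divisorial case and the flip in the
small case. Then $G^0$ acts on $X_{i+1}$.

On both $X_i$ and $X_{i+1}$, the divisor $D_\lambda$ is the pullback of the same
divisor on $Z_i$. Let $C$ be a bounded curve on $X_{i+1}$. Its image in $Z_i$ is a
point or a bounded curve. In the second case this image comes from a bounded curve on
$X_i$, by Lemma~\ref{lem-lift}(2). In both cases $D_\lambda\cdot C\geq0$. Since
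$(X_{i+1},B+\lambda A)$ is klt, $D_\lambda$ is $G$-nef on $X_{i+1}$ by
Lemma~\ref{lem-ray}. So the construction continues.

\emph{Step 3: proof of (3).}
Suppose that the sequence is infinite and that $\lambda_i>s$ for all $i$, where $s>0$
is rational. Then it is an MMP for the klt pair $(X,B+sA)$, whose boundary is big. By
Theorem~\ref{thm-hqz}, there is a positive integer $N$ such that $ND_0$ and $NA$ are
Cartier on every $X_i$. Choose a curve $C_i$ spanning $R_i$ with
$-D_0\cdot C_i\leq2n$. Then
\[
\lambda_i=\frac{-ND_0\cdot C_i}{NA\cdot C_i}
\]
is a ratio of two positive integers, bounded by $2nN$ and $2nN/s$ respectively. So
there are $k$ and $\lambda>0$ such that $\lambda_i=\lambda$ for all $i\geq k$.

Apply Lemma~\ref{lem-bpf} to $(X_k,B+\lambda A)$. We obtain an equivariant morphism
$X_k\to Z$ such that $D_\lambda$ is the pullback of a divisor $D_Z$ positive on bounded
curves. Suppose that, for some $i\geq k$, the induced map $X_i\dashrightarrow Z$ is a
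morphism and $D_\lambda$ is the pullback of $D_Z$. The curve $C_i$ is bounded and
$D_\lambda\cdot C_i=0$, so its image in $Z$ is a point. Hence the $i$-th step takes
place over $Z$, and the same properties hold for $X_{i+1}$.

Therefore all the maps $X_k\dashrightarrow X_i$ are weak log canonical models of
$(X_k,B+\lambda A)$ over $Z$. They are pairwise distinct, because each step increases
some discrepancy of $(X_i,B)$ and decreases none. This contradicts
Theorem~\ref{thm-finite}.
\end{proof}

Step 3 could also be deduced from Hashizume's recent theorem \cite{Has26} that every
MMP with big klt boundary terminates.

\begin{theorem}\label{thm-pairs}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair, let $G$ act on $X$, and put
$D\coloneqq K_X+\Delta$. Then there is a finite $G^0$-equivariant $D$-MMP
$X\dashrightarrow Y$ with the following properties.
\begin{enumerate}
\item If $D$ is not $G$-pseudo-effective, then $(Y,\Delta_Y)$ is a $G^0$-equivariant
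Mori fibre space.
\item If $D$ is $G$-pseudo-effective, then $D_Y$ lies in the closure of
$\Mov(Y)+I(Y)$. If moreover every $D$-MMP terminates, then $D_Y$ is $G$-nef.
\item If $D$ is $G$-big, then $D_Y$ is $G$-nef, and there is a $G^0$-equivariant
crepant birational morphism $(Y,\Delta_Y)\to(Z,\Delta_Z)$ such that $K_Z+\Delta_Z$ is
positive on every bounded curve.
\end{enumerate}
\end{theorem}

\begin{proof}
First consider any equivariant $D$-MMP which ends with a Mori fibre space. A general
complete intersection curve in a general fibre is movable, bounded and $D$-negative.
By Lemma~\ref{lem-transfer}, $D$ is then not $G$-pseudo-effective on $X$.

Run the program of Proposition~\ref{prop-scaling} with $B=\Delta$ and a general,
sufficiently ample $\Q$-divisor $A$. If it does not end with a Mori fibre space, then
$\inf\lambda_i=0$. Each $D+\lambda_iA$ is $G$-nef on $X_i$, hence
$G$-pseudo-effective on $X$ by Lemma~\ref{lem-transfer}. In the limit, $D$ is
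$G$-pseudo-effective. This proves (1).

Suppose that $D$ is $G$-pseudo-effective, so that no Mori fibre space occurs. If the
program is finite, then $D$ is $G$-nef on its last model $Y$, and (2) follows from
Lemma~\ref{lem-dual}. Otherwise take $Y=X_k$, with $k$ so large that all the later
steps are flips. For $i\geq k$, the class $D+\lambda_iA$ lies in the closure of
$\Amp(X_i)+I(X_i)$. Its transform on $Y$ therefore lies in the closure of
$\Mov(Y)+I(Y)$. Letting $i\to\infty$ proves (2).

Suppose that $D$ is $G$-big. In this case we make a different choice of program. By
Lemma~\ref{lem-dual} and the rationality of $I(X)$,
\[
D+\theta\equiv A_1+E
\]
with $\theta\in I(X)$, an ample $\Q$-divisor $A_1$ and a $\Q$-divisor $E\geq0$. Take a
rational $\eta\in(0,1)$ such that $(X,B)$ is klt for $B\coloneqq\Delta+\eta E$. For
large $m$, a general $A\sim_\Q mA_1$ satisfies the assumptions of
Proposition~\ref{prop-scaling}. Put $t_0\coloneqq\eta/m$. Then
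\begin{equation}\label{eq-big}
K_X+B+t_0A\equiv(1+\eta)D+\eta\theta.
\end{equation}
Run the program for $(X,B)$ and $A$ as long as $\lambda_i>t_0$. The transform of
$\theta$ lies in $I(X_i)$, so it vanishes on $R_i$. The left side of \eqref{eq-big} is
negative on $R_i$, and hence $D\cdot R_i<0$. So these steps form a $D$-MMP, and they
cannot lead to a Mori fibre space.

By Proposition~\ref{prop-scaling}(3), we reach $Y=X_k$ with
$\lambda_k\leq t_0<\lambda_{k-1}$. On $Y$, the left side of \eqref{eq-big} is $G$-nef,
and so is $D_Y$. Lemma~\ref{lem-bpf} for $(Y,B+t_0A)$ gives a contraction
$\pi\colon Y\to Z$. By \eqref{eq-big}, it contracts exactly the bounded curves on which
$D_Y$ vanishes. It is birational, because $D_Y$ is $G$-big and so cannot vanish on a
movable bounded curve. By Theorem~\ref{thm-cone}(2), $K_Z+\Delta_Z$ is $\Q$-Cartier
and $D_Y=\pi^*(K_Z+\Delta_Z)$. Finally, a bounded curve in $Z$ lifts to a bounded curve
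in $Y$ which is not contracted, and $D_Y$ is positive on the latter.
\end{proof}

\begin{lemma}\label{lem-uniruled}
Let $X$ be smooth. Then the action is uniruled if and only if $K_X$ is not
$G$-pseudo-effective.
\end{lemma}

\begin{proof}
A rational curve $C$ through a very general point is free
\cite[Theorem~II.3.11]{Kol96}. So its class is movable and $K_X\cdot C\leq-2$. If $C$
is bounded, then $K_X$ is not $G$-pseudo-effective.

Conversely, if $K_X$ is not $G$-pseudo-effective, Theorem~\ref{thm-pairs}(1) gives a
model $Y$ which is an equivariant Mori fibre space. Its general fibres are covered by
rational curves, and these are bounded. Their transforms on $X$ are bounded by
Lemma~\ref{lem-lift}(3), applied to a common resolution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Apply Theorem~\ref{thm-pairs} with $\Delta=0$. All the $X_i$ are $\Q$-factorial
terminal. Assertions (1) and (2), and the claim about termination in
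Remark~\ref{rem-scope}, follow from Lemma~\ref{lem-uniruled}. The action is of general
type exactly when $K_X$ is $G$-big. In that case the variety $Z$ of
Theorem~\ref{thm-pairs}(3) has canonical singularities, being a crepant image of a
terminal variety. So it is a $G$-canonical model.
\end{proof}

\section{Uniqueness of the models}

Here we prove Theorem~\ref{main-thm-unique} and Corollary~\ref{main-cor-mrc}. The
classical uniqueness proofs (cf.~\cite[\S3.8]{KM98} and \cite[\S4]{PS14}) test the
canonical divisor only on curves contracted by a common resolution. By
Lemma~\ref{lem-lift}(3) all such curves are bounded, which is why these proofs can be
adapted.

We use the negativity lemma \cite[Lemma~3.39]{KM98}: if $p$ is a birational morphism,
$-\Xi$ is a $p$-nef $\R$-divisor and $p_*\Xi\geq0$, then $\Xi\geq0$.

\begin{proof}[Proof of Theorem~\ref{main-thm-unique}]
Take a smooth model $W$ with morphisms $p\colon W\to Y$ and $q\colon W\to Y'$. In all
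three cases $Y$ and $Y'$ have canonical singularities. So
\[
K_W=p^*K_Y+E=q^*K_{Y'}+E',
\]
where $E\geq0$ is $p$-exceptional and $E'\geq0$ is $q$-exceptional.

(1) Suppose that a prime divisor $P\subset W$ is $q$-exceptional but not
$p$-exceptional. Then $\mult_PE'>0$, since $Y'$ is terminal. As $Y'$ is
$\Q$-factorial, for each $\delta\in N^1(Y)$ there is a unique $q$-exceptional
$\R$-divisor $F_\delta$ which is numerically equivalent to $p^*\delta$ over $Y'$. It
depends linearly on $\delta$. Hence
\begin{equation}\label{eq-mult}
\mult_P(E'+F_\delta)>0
\end{equation}
for all small $\delta$.

Since $Y$ is $G$-quasi-minimal, we can choose such a $\delta$ with
\[
K_Y+\delta\equiv M+\theta,
\]
where $\theta\in I(Y)$ and $M$ is an effective $\R$-divisor whose support does not
contain $p(P)$. The class $p^*\theta$ lies in $I(W)$. So it vanishes on the curves
contracted by $q$, which are bounded. Therefore
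\[
\Xi\coloneqq p^*M+E-E'-F_\delta
\]
is numerically trivial over $Y'$. Also $q_*\Xi=q_*(p^*M+E)\geq0$. By the negativity
lemma, $\Xi\geq0$. But $P$ is not a component of $p^*M+E$, so $\mult_P\Xi<0$ by
\eqref{eq-mult}. This is a contradiction.

(2) We only use that $K_Y$ and $K_{Y'}$ are non-negative on bounded curves. A curve $C$
contracted by $p$ is bounded, so
\[
(E'-E)\cdot C=-K_{Y'}\cdot q_*C\leq0.
\]
Since $p_*(E'-E)\geq0$, the negativity lemma gives $E'\geq E$. By symmetry $E=E'$,
that is, $p^*K_Y=q^*K_{Y'}$.

(3) The argument for (2) gives $p^*K_Y=q^*K_{Y'}$. A curve in $W$ is contracted by $p$
if and only if it is bounded and $p^*K_Y$ vanishes on it. The same holds for $q$. So
$p$ and $q$ contract the same curves, and $\psi$ is an isomorphism by the rigidity
lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor-mrc}]
We prove existence by induction on $\dim X$. If the action is not uniruled, take the
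identity map. Otherwise, Theorem~\ref{main-thm} gives an equivariant Mori fibre space
$Y\to T$. Apply the induction hypothesis to the canonical resolution of $T$, and let
$T'\to Z$ be the resulting fibration. By Lemma~\ref{lem-lift}(3), we may replace $T'$
with a higher smooth model and assume that $T'\to T$ is a morphism. Take a smooth model
$X'$ with morphisms to $Y$ and $T'$, and let $\pi\colon X'\to Z$ be the composition.

The general fibres of $Y\to T$ are Fano varieties with terminal singularities, so they
are rationally connected \cite{ZhQ06}. By \cite[Corollary~1.3]{GHS03}, so are the
general fibres of $\pi$. Let $C$ be a curve contracted by $\pi$. Its image in $T'$, and
hence in $T$, is a point or a bounded curve. The class $-K_Y$ is invariant and ample
over $T$. So $C$ is bounded by parts (1) and (3) of Lemma~\ref{lem-lift}.

For uniqueness, note that boundedness depends only on the numerical class. So the
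bounded rational curves on $Z$ form countably many families. None of them dominates
$Z$, and thus a very general point of $Z$ lies on no such curve.

Let $\pi'$ be a second fibration as in the statement. We may assume that it is defined
on the same model $X'$. Two very general points of a very general fibre of $\pi'$ are
joined by a bounded rational curve. By the previous paragraph, $\pi$ contracts this
curve. So $\pi$ contracts the very general fibre of $\pi'$, and vice versa. As both have
connected fibres, they are birationally equivalent.
\end{proof}

\section{Centralizers and normalizers}

It remains to prove Corollaries~\ref{main-cor-hyp} and~\ref{main-cor-comm}. Both rest
on the fact that $\Comm(G)$ permutes the models.

\begin{proof}[Proof of Corollary~\ref{main-cor-comm}]
Let $\varphi\colon X\dashrightarrow Y$ be a model and $h\in\Comm(G)$. Then
$\varphi\circ h$ is also a model. The two resulting groups of automorphisms of $Y$ are
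commensurable, so they have the same periodic classes. Hence $\varphi\circ h$ is
$G$-canonical or $G$-quasi-minimal whenever $\varphi$ is. By
Theorem~\ref{main-thm-unique}, the map $\varphi\circ h\circ\varphi^{-1}$ is an
automorphism of $Y$ in the first case, and a pseudo-automorphism in the second.

(1) Let $\Gamma$ be the group of elements of the centralizer which act trivially on
$N^1(X_{\can})$. It is a closed subgroup of the stabilizer of an ample class, so it is
an algebraic group \cite{Fuj78,Lie78}. Suppose that its identity component $\Gamma_0$
is non-trivial. The commuting actions of $G$ and $\Gamma_0$ lift to the canonical
resolution $W$ of $X_{\can}$. The divisor $K_W$ is $G$-big, by
Lemma~\ref{lem-transfer} applied to a smooth model dominating $X$ and $W$.

If $\Gamma_0$ is an abelian variety, let $T\subset\Gamma_0$ be any curve. Otherwise,
let $T$ be a subgroup isomorphic to $\mathbb{G}_a$ or $\mathbb{G}_m$. For $x\in W$,
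let $C_x$ be the closure of $T\cdot x$. For general $x$ these closures form a covering
family of curves. The degrees of all the $C_x$ are bounded, and $g(C_x)=C_{g(x)}$ for
$g\in G$. So the class of a general $C_x$ is movable and periodic.

If $T$ is $\mathbb{G}_a$ or $\mathbb{G}_m$, then $C_x$ is a free rational curve, and
$K_W\cdot C_x<0$. If $\Gamma_0$ is an abelian variety, then the $\Gamma_0$-linearized
line bundle $K_W$ pulls back to the trivial bundle under the orbit map, and
$K_W\cdot C_x=0$. Both cases contradict the $G$-bigness of $K_W$. So $\Gamma$ is
finite.

(2) Suppose first that $G$ is primitive and that its action is uniruled. The fibration
of Corollary~\ref{main-cor-mrc} is preserved by all of $G$, because it is unique. Its
base has dimension less than $\dim X$, so it is a point. Then every curve is bounded,
and $G$ has finite image in $\GL(N^1(X))$. This proves the criterion.

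Now let $Y$ be a $G$-quasi-minimal model. We argue as in \cite[\S5]{JM22}. The group of
pseudo-automorphisms of $Y$ acts on $N^1(Y)$, preserving its rational structure. An
element of the kernel sends ample divisors to ample divisors, so it is biregular. By
\cite{Fuj78,Lie78}, the kernel contains $\Aut_0(Y)$ with some finite index $J_1$. The
torsion subgroups of $\GL_{\rho(Y)}(\Q)$ have order at most a constant $J_2$
\cite[Lemma~5.2]{JM22}. Every torsion subgroup of the connected Lie group $\Aut_0(Y)$
has an abelian subgroup of index at most a constant $J_3$ \cite{Lee76}. So we may take
$J=J_1J_2J_3$.
\end{proof}

Inequalities of the following kind, derived from Siu's bigness criterion, appear in
the work of Matsuzawa and Wang \cite{MW24} and of Xie \cite{Xie24}. We include the
short proof for automorphisms.

\begin{lemma}\label{lem-hyp}
Let $f$ be a cohomologically hyperbolic automorphism of a smooth projective variety
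$X$, and $A$ an ample divisor. Then $(f^m)^*A+(f^{-m})^*A-2A$ is big for $m\gg0$.
\end{lemma}

\begin{proof}
Put $n\coloneqq\dim X$, $A_m\coloneqq(f^m)^*A$ and $L_m\coloneqq A_m+A_{-m}$. Write
$d_j\coloneqq d_j(f)$, and let $d_p$ be the largest of these numbers. Then
\[
L_m^n\geq A_m^p\cdot A_{-m}^{n-p}=A_{2m}^p\cdot A^{n-p}=d_p^{2m}e^{o(m)}.
\]
Since $d_{n-1-j}(f^{-1})=d_{j+1}$, we have for $0\leq j\leq n-1$
\[
A_m^j\cdot A_{-m}^{n-1-j}\cdot A\leq(d_jd_{j+1})^me^{o(m)}.
\]
As $d_jd_{j+1}<d_p^2$, it follows that $L_m^n>2n\,L_m^{n-1}\cdot A$ for $m\gg0$. So
$L_m-2A$ is big by Siu's criterion \cite[Theorem~2.2.15]{Laz04}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor-hyp}]
Let $G\leq\Aut(X)$ contain $f$, and choose a large $m$ with $f^m\in G^0$. The big class
of Lemma~\ref{lem-hyp} then lies in $I(X)$. A big class is positive on every non-zero
movable class. So there is no non-zero periodic movable class, and the action is of
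general type.

For $G=\langle f\rangle$, Theorems~\ref{main-thm} and~\ref{main-thm-unique} give the
unique model $X_f$. Let $h\colon X\dashrightarrow X'$ be a birational conjugacy from
$f$ to $f'$. The composition of $h$ with $X'\dashrightarrow X'_{f'}$ is an
$\langle f\rangle$-canonical model of $X$. So (1) follows from uniqueness. Assertions
(2) and (3) follow from Corollary~\ref{main-cor-comm}(1).
\end{proof}

We close with an example inside the Cremona group.

\begin{example}
Let $E=\mathbb{C}/\Z[\zeta]$ with $\zeta$ a primitive sixth root of unity, and let
$V=E^3/\langle\zeta\rangle$. The threefold $V$ is rational \cite{OT15}, and
$G=\SL_3(\Z)$ acts faithfully on it. The class of a curve in $E^3$ is a non-zero
semi-positive Hermitian form. If it were periodic, it would be fixed by $\SL_3(\R)$ by
Zariski density, which is impossible. So $V$ has no bounded curve.

Let $V'\to V$ be the relative canonical model of a resolution of $V$. It exists by
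\cite{BCHM10}, and $G$ acts on it. By Lemma~\ref{lem-lift}(3), the bounded curves of
$V'$ are exactly the contracted ones, and $K_{V'}$ is positive on them. So the rational
variety $V'$ is the $G$-canonical model. By Theorem~\ref{main-thm-unique}(3), the group
$\Comm(G)$ acts biregularly on $V'$. It permutes the bounded curves, so its action
descends to $V$. Hence the commensurator of this copy of $\SL_3(\Z)$ in
$\Bir(\mathbb{P}^3)$ is contained in $\Aut(V)$.
\end{example}

\end{document}
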